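\documentclass{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\bric}{\mathbf{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\dv}{\mathrm{div}\,}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}

\title{Collisionless matter under the Einstein flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}

\maketitle

\begin{abstract}
Let $-N^2dt^2+g(t)$, $t\in[t_0,t_*)$, be a spacetime foliated by closed
slices of constant mean curvature $t$, with second fundamental form $k$
and with $0\notin[t_0,t_*]$. Klainerman and Rodnianski showed that a
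vacuum solution in dimension $3+1$ continues past $t_*$ if $k$ and
$\nabla\log N$ stay bounded. We prove that the same condition continues
solutions of the massive Einstein--Vlasov system, in every dimension
and with no symmetry, smallness or assumed bound on the matter. We also
prove a criterion of this kind for the Einstein--Euler system. This
answers a question of Shao.
\end{abstract}

\section{Introduction}

The Einstein equations become an evolution equation for a Riemannian
metric once the spacetime is written as $\mathbf g=-N^2dt^2+g(t)$ on
$M\times[t_0,t_*)$. The metric moves with velocity $\p_tg=-2Nk$, where
$N$ is the lapse and $k$ is the second fundamental form. We speak of a
\emph{CMC solution} if $\tr k=t$, and we say that it \emph{extends past
$t_*$} if it is the restriction of a smooth CMC solution on a longer
time interval.

Anderson \cite{An} showed that a vacuum solution extends as long as its
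curvature is bounded. Klainerman and Rodnianski \cite{KR} found a
condition that involves one derivative fewer.

\begin{theorem}[Klainerman--Rodnianski]
A vacuum CMC solution on a closed three-manifold, with $t_*<0$, extends
past $t_*$ if $|k|+|\nabla\log N|$ is bounded on $M\times[t_0,t_*)$.
\end{theorem}

Parlongue \cite{Pa}, for maximal foliations, and Wang \cite{Wa}
replaced the supremum in time by an integral. Shao \cite{Sh} included
scalar and Maxwell fields, assuming in addition that the matter field
is bounded. These proofs use a representation formula for wave
equations in dimension $3+1$. In \cite[Section 1.4]{Sh} Shao left open
whether such criteria hold for the Einstein--Vlasov and Einstein--Euler
systems. For Vlasov matter, the geometric continuation criteria that we
know of assume symmetry; see for example \cite{Re,DR}.

Our main result is the following.

\begin{theorem}
\label{thm-main}
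Let $M$ be a closed manifold of dimension $n\ge3$ and let
$0\notin[t_0,t_*]$. Let $(\mathbf g,f)$ be a smooth CMC solution on
$M\times[t_0,t_*)$ of the Einstein--Vlasov system for particles of mass
one, with $f(t_0)$ compactly supported. If
\begin{equation}
\label{eq-hyp}
\sup_{M\times[t_0,t_*)}\big(|k|+|\nabla N|\big)<\infty,
\end{equation}
then the solution extends past $t_*$.
\end{theorem}

The lapse is always bounded above, so (\ref{eq-hyp}) follows from the
Klainerman--Rodnianski condition. Nothing is assumed about $f$ after the
initial time. The difficulty is that derivatives of $f$ are governed by
the curvature, on which (\ref{eq-hyp}) gives no pointwise bound. The
Euler case is Theorem \ref{thm-euler}.

The proof starts from the idea with which \v Se\v sum \cite{Se} showed
that a Ricci flow with bounded velocity has bounded curvature. One
freezes a slice so late that the metric has almost no time left to
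move, and magnifies until this slice looks Euclidean. All later slices
then look Euclidean as well, and information on their Ricci curvature
controls the rest of their geometry. The Einstein flow does not smooth,
so we cannot pass to a limit. We stop at a magnification of order $J$
and show that a high Sobolev norm grows by a fixed factor in each unit
of rescaled time, as long as it is below $2^{J/2}$. If the frozen slice
is late enough, the remaining time is too short to reach that size.

This balance is a form of the logarithmic argument of Beale, Kato and
Majda \cite{BKM}. We regain a derivative along particle trajectories by
combining the Raychaudhuri equation with an elliptic estimate, as was
done for null hypersurfaces in \cite{KR2,ST}. It works here because
massive particles are slower than light, a fact that also underlies the
Glassey--Strauss criterion \cite{GS} for the Vlasov--Maxwell system.

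\section{Background}

Write $\nu=N^{-1}\p_t$ and normalize the Einstein equations as
$\bric-\frac12\mathbf R\,\mathbf g=\mathbf T$. A particle is a point
$(x,p)\in T^*M$. It has energy $w=\sqrt{1+|p|_g^2}$ and momentum
$\mathbf p=w\nu+p^\sharp$, and it follows the flow of the Hamiltonian
$Nw$. The Vlasov equation says that $f(t,x,p)\ge0$ is constant along
this flow, and
$$\mathbf T=\int f\,\mathbf p\otimes\mathbf p\,\frac{dp}{w\sqrt{\det g}}.$$
We write $\cM$ for any quantity $\int f\,\Phi(g,p)\,dp$ with $\Phi$
smooth. The components of $\bric$ with respect to $\nu$ and $\p_i$ are
of this form, and $\bric(\nu,\nu)\ge0$. When $\tr k$ is constant on
each slice, the Einstein equations give
\begin{gather}
\label{eq-evol}
\p_tg=-2Nk,\qquad \p_tk=-\nabla^2N+N(\ric+k*k+\cM),\\
\label{eq-constr}
\dv k=\cM,\qquad -\Delta N+\big(|k|^2+\bric(\nu,\nu)\big)N=\p_t\tr k.
\end{gather}
Smooth data on a closed manifold that satisfy the constraints, with $f$
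compactly supported, have a smooth development \cite{CB,Ri}.

\begin{lemma}
\label{lem-apriori}
Under (\ref{eq-hyp}) there is $\Lambda\ge1$ such that
$\Lambda^{-1}\le N\le\Lambda$, $|k|+|\nabla N|+f\le\Lambda$, and
$|p|_g\le\Lambda$ on the support of $f$.
\end{lemma}

\begin{proof}
Since $|k|^2\ge t^2/n$, the maximum principle in (\ref{eq-constr})
gives $N\le n/t^2$. Along a trajectory
\begin{equation}
\label{eq-w}
\frac{dw}{dt}=\frac Nw\,k(p,p)-\langle p,\nabla N\rangle,
\end{equation}
so $\frac d{dt}\log w$ is bounded. Thus $f$ is bounded and has bounded
support in $p$. It follows that $\bric(\nu,\nu)$ is bounded, and
(\ref{eq-constr}) at a minimum of $N$ bounds $N$ from below.
\end{proof}

We will describe the particles by solutions of the Hamilton--Jacobi
equation
\begin{equation}
\label{eq-HJ}
\p_tS+Nw=0,\qquad w=\sqrt{1+|\nabla S|^2}.
\end{equation}
The graph of the spatial differential $dS$ is invariant under the
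particle flow, and the particles on it have velocity $b=N\nabla S/w$.

\begin{lemma}[Raychaudhuri equation]
\label{lem-ray}
Let $S$ solve (\ref{eq-HJ}), and put $U=w\nu+\nabla S$,
$$a^{ij}=g^{ij}-w^{-2}\nabla^iS\nabla^jS,\qquad A=\nabla^2S-wk,\qquad
\Theta=a^{ij}A_{ij}.$$
Then
\begin{equation}
\label{eq-ray}
(\p_t+b\cdot\p)\Theta=-\frac Nw\Big(a^{il}a^{jm}A_{ij}A_{lm}+\bric(U,U)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The spacetime gradient of $S$ is the unit timelike vector
$U=\frac wN(\p_t+b)$. Hence the spacetime Hessian $\mathbf D^2S$
annihilates $U$. Its restriction to a slice is $A$, and
$\nu\equiv-\nabla S/w$ modulo $U$. So its trace is $\Theta$ and its
squared norm is $a^{il}a^{jm}A_{ij}A_{lm}$. Now apply the Bochner
formula to $\mathbf g(U,U)=-1$.
\end{proof}

Note that $a$ is uniformly elliptic when $|\nabla S|$ is bounded. To
exploit this we need a substitute for the H\"older spaces. Let $P_j$,
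$j\ge0$, be the inhomogeneous Littlewood--Paley projections on
$\mathbb R^n$ (see \cite[Chapter 2]{BCD}).

\begin{definition}
For $J\ge2$ put
$$c_j=2^{-j/2}+J^{-1}2^{-j/J},\qquad
\|u\|_X=\sup_jc_j^{-1}\|P_ju\|_\infty.$$
The norm of $X^m$ is the sum of the $X$ norms of the derivatives of
order at most $m$.
\end{definition}

The sequence $c_j$ decreases, $c_{j+1}\ge2^{-1/2}c_j$, and $\sum c_j$
is bounded independently of $J$. In particular $\|u\|_{X^m}$ is
uniformly equivalent to $\sup_j2^{mj}c_j^{-1}\|P_ju\|_\infty$.

\begin{lemma}
\label{lem-X}
The following hold with constants independent of $J$.
\begin{enumerate}
\item[(a)] $C^{-1}\|u\|_\infty\le\|u\|_X\le C\|u\|_{C^{1/2}}$, and
$\|u\|_X\le C(J\|u\|_\infty+2^{-J}\|u\|_{C^1})$.
\item[(b)] $\|uv\|_X\le C\|u\|_X\|v\|_X$.
\item[(c)] If $\phi$ is a diffeomorphism with $\p\phi$, $(\p\phi)^{-1}$
and $\p^2\phi$ bounded, then $\|u\circ\phi\|_X\le C\|u\|_X$.
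\item[(d)] If $a$ is uniformly elliptic and bounded in $C^1$, then
$$\|u\|_{X^2}\le C(\|a^{ij}\p_i\p_ju\|_X+\|u\|_\infty).$$
\item[(e)] If $\p_tu+b\cdot\p u=G$, then
$$\|u(t)\|_X\le\|u(0)\|_X+C\int_0^t\big(\|G\|_X+\|b\|_{X^1}\|u\|_X\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two inequalities follow from $\sum c_j\le C$ and
$c_j\ge2^{-j/2}$. For the last one use $c_j\ge1/(4J)$ when $j\le2J$,
and $2^{-j}\le2^{-J}c_j$ when $j>2J$.

(b) Let $\|u\|_X=\|v\|_X=1$. The two paraproducts contribute at most
$Cc_j$ to $P_j(uv)$, because $u$ and $v$ are bounded. The remainder
contributes at most $C\sum_{i\ge j-5}c_i^2\le Cc_j$.

(c) We have
$\|P_j((P_iu)\circ\phi)\|_\infty\le C2^{-|i-j|}\|P_iu\|_\infty$.
For $j\ge i$ this is the Lipschitz bound on $(P_iu)\circ\phi$. For
$j<i$, write $P_iu$ as the divergence of a field of size
$C2^{-i}\|P_iu\|_\infty$ and integrate by parts. Now sum over $i$, using
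$c_i\le2^{|i-j|/2}c_j$.

(d) For constant $a$ the estimate holds for each $P_ju$. In general,
the cut-off of $a-a(x_0)$ to a ball of radius $r$ about $x_0$ has
$C^{1/2}$ norm at most $Cr^{1/2}$. By (a) and (b) we can therefore
freeze the coefficients on balls of a fixed small radius. The
localization error is at most $C\|u\|_{X^1}\le C\|u\|_{C^{3/2}}$. It is
absorbed by interpolation between $C^0$ and $C^2$, since
$\|u\|_{C^2}\le C\|u\|_{X^2}$.

(e) By the maximum principle for $P_ju$, it suffices to show
$\|[P_j,b\cdot\p]u\|_\infty\le Cc_j$ when $\|b\|_{X^1}=\|u\|_X=1$.
Let $b'=\sum_{i\le j-5}P_ib$ and $b''=b-b'$. The commutator with $b'$
sees only frequencies of $u$ comparable to $2^j$, and is at most
$Cc_j\|\p b\|_\infty$. Next, $\|b''\|_\infty\le C2^{-j}c_j$, which
bounds $b''\cdot\p P_ju$ and the first term of
$$P_j(b''\cdot\p u)=P_j\dv(b''u)-P_j(u\,\dv b'').$$
The second term is at most $Cc_j$ by (b).
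\end{proof}

For Sobolev norms we use Moser's inequality \cite{Mo}.

\begin{lemma}
\label{lem-moser}
Let $\Omega$ be a ball or a product of balls. If $u_1,\dots,u_m$ are
bounded on $\Omega$ and $\sum|\beta_i|\le r$, then
$$\|\p^{\beta_1}u_1\cdots\p^{\beta_m}u_m\|_{L^2}\le C\sum\|u_i\|_{H^r},$$
where $C$ depends on $\Omega$, $m$, $r$ and the bounds. Consequently,
if $\Psi$ is a diffeomorphism of $\Omega$ onto its image and $u$,
$\p\Psi$, $(\p\Psi)^{-1}$ are bounded, then
\begin{equation}
\label{eq-comp}
\|u\|_{H^r(\Psi(\Omega))}\le C\big(\|u\circ\Psi\|_{H^r(\Omega)}+\|\p\Psi\|_{H^r(\Omega)}\big).
\end{equation}
\end{lemma}

To get (\ref{eq-comp}), expand $(\p^\alpha u)\circ\Psi$ by the chain
rule. Each term is a bounded multiple of a product of derivatives of
$u\circ\Psi$ and of $\p\Psi$, of total order $|\alpha|$.

\section{Rescaling argument}

We now prove Theorem \ref{thm-main}.

\begin{proof}
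Fix an integer $s>n/2+1$. We will bound $(g,k,f)$ in
$H^{s+1}\times H^s\times H^s$ up to time $t_*$. Constants $C$ depend
only on $n$, $s$ and $\Lambda$. So do four small parameters, which are
chosen in this order: first $\tau$ and $\eta$, then
$\kappa\le\min(\tau,\eta)^{3/2}$, then $\delta<t_*-t_0$.

Freeze the slice $t_1=t_*-\delta$. Take $J$ large, depending on all of
the above and on the solution at time $t_1$, and put
$$\ell=\kappa/J.$$
Replace $\mathbf g$ by $\ell^{-2}\mathbf g$, the time by
$(t-t_1)/\ell$, the momentum $p$ by $p/\ell$, and $f$ by $\ell^2f$. We
keep the same letters. The rescaled solution lives on $[0,\delta/\ell)$
and satisfies (\ref{eq-evol}) and (\ref{eq-constr}) with
$\p_t\tr k=\ell^2$. By Lemma \ref{lem-apriori},
\begin{equation}
\label{eq-small}
\Lambda^{-1}\le N\le\Lambda,\qquad |k|+|\nabla N|\le\Lambda\ell,\qquad
f\le\Lambda\ell^2,
\end{equation}
and $|p|_g\le\Lambda$ on the support of $f$. These facts are unaffected
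if we move the solution by a time-independent diffeomorphism of $M$,
which we will do repeatedly.

Let $\bar g$ be the rescaled frozen metric. It stays fixed throughout.
For large $J$, its normal coordinates are defined on all balls of radius
$10$, and in them $\bar g$ is within $\ell$ of the Euclidean metric
$g_E$ in $C^{s+4}$. We use these charts at the points of a maximal
$\frac12$-separated set, together with a partition of unity $\{\chi\}$
that is supported in the unit balls and has uniformly bounded
derivatives. The overlap is uniformly bounded.

On $M$, the norm of $u$ in $X^m$ is the supremum of the norms of the
$\chi u$. Sobolev norms on $M$ and $T^*M$ are obtained by summing
squares over the charts. By Lemma \ref{lem-X}(b) and (c), other cutoffs
give equivalent norms, and Lemma \ref{lem-X} holds on $M$ with uniform
constants. We will often use that Lipschitz functions are multipliers
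of $X$.

Put $h=g-\bar g$ and let $V^i=g^{ab}(\Gamma^i_{ab}-\bar\Gamma^i_{ab})$
be the DeTurck field \cite{DT}. The usual expansion of $\ric$ turns
(\ref{eq-evol}) into
\begin{equation}
\label{eq-k}
\p_tk_{ij}=-\frac N2g^{ab}\p_a\p_bh_{ij}+\frac N2(\p_iV_j+\p_jV_i)-\p_i\p_jN+Q_{ij}
\end{equation}
in each chart. Here $Q$ is a sum of terms $\p h*\p h$, $\p h*\p N$,
$k*k$, $\cM$, $\ell$, $\ell\,\p h$ and $\ell\,\p N$, with coefficients
that are smooth functions of $(x,g,N)$. Moreover
$g^{ab}\p_t\Gamma_{ab}=-2\dv(Nk)+\nabla(N\tr k)$. Because of the
momentum constraint, no derivative of $k$ survives in
\begin{equation}
\label{eq-V}
\p_tV=Nk*\bar\nabla g+k*\nabla N+N\cM.
\end{equation}

We also carry along an auxiliary vector field $W$, which changes only
when we change coordinates. Define
$$E=\vol(\bar g)^{1/2}+\|h\|_{H^{s+1}}+\|k\|_{H^s}+\|f\|_{H^s}+\|W\|_{H^s},
\qquad D=\|h\|_\infty+\|W\|_{C^1}.$$
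Call a time $t'$ \emph{good} if at that time
\begin{equation}
\label{eq-good}
\|h\|_{X^1}\le\eta,\qquad\|V-W\|_\infty\le\ell,\qquad D\le\kappa^2,\qquad
E\le2^{J/4}.
\end{equation}
At time $0$ we take $W=0$. Then $h=0$, $V=0$, and $E$ is at most
$\ell^{-n/2}$ times a constant independent of $J$. So $E(0)\le2^{J/8}$
for large $J$, and $0$ is good.

Let $t'$ be good. Let $I$ be the largest subinterval of
$[t',t'+\tau]\cap[0,\delta/\ell)$ starting at $t'$ on which
\begin{equation}
\label{eq-boot}
\|h\|_{X^1}\le\eta^{3/4},\qquad E\le2^{J/2}.
\end{equation}
On $I$ the quantities $h$, $\p h$, $k$, $N$, $\p N$ and $f$ are bounded.
Lemma \ref{lem-moser} gives $\|\cM\|_{H^s}+\|V\|_{H^s}\le CE$.
Differentiate the lapse equation up to $s$ times and use the $H^2$
estimate for operators with Lipschitz coefficients. By Lemma
\ref{lem-moser} this gives $\|N\|_{H^{s+2}}\le C(E+\|N\|_{H^{s+1}})$.
Since $\|N\|_{L^2}\le CE$, interpolation yields
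\begin{equation}
\label{eq-N}
\|N\|_{H^{s+2}}\le CE.
\end{equation}
Integrating (\ref{eq-evol}) and (\ref{eq-V}), we find on $I$
\begin{equation}
\label{eq-drift}
\|V-W\|_\infty\le C\ell,\qquad D(t)\le D(t')+C\ell\le2\kappa^2.
\end{equation}
So each of $k$, $\p N$, $\cM$ and $V-W$ is at most $C\ell$ in
$L^\infty$ and, by the Sobolev embedding, at most $C2^{J/2}$ in $C^1$.
Lemma \ref{lem-X}(a) and $J\ell=\kappa$ give
\begin{equation}
\label{eq-X}
\|k\|_X+\|\p N\|_X+\|\cM\|_X+\|V-W\|_X+\|V\|_X+\|h\|_X\le C\kappa.
\end{equation}
For the last two terms we also used $\|W\|_{C^1}\le\kappa^2$ and
$\|h\|_{C^{1/2}}\le C\|h\|_\infty^{1/2}$.

Our first claim is the step in which closeness to the frozen slice and
the Ricci curvature control the metric. On average in time, $\ric$ is
no worse than one derivative of $k$.

\begin{claim}
\label{cl-metric}
On $I$ we have $\|h\|_{X^1}\le C\eta$. If $t'+\tau\in I$, then
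$\|h(t'+\tau)\|_{X^1}\le C\eta^{3/2}$.
\end{claim}

\begin{proof}
In a chart let $N_0(t)$ be the value of $N$ at the center, and let
$m=Ng^{-1}-N_0g_E^{-1}$. Then $\|m\|_{X^1}\le C\eta^{3/4}$ there.
Multiplying (\ref{eq-k}) by $\chi$ gives
$$\p_t(\chi k)+\tfrac12N_0\Delta_E(\chi h)=\p_aG^a+G^0,$$
where $\Delta_E$ is the Euclidean Laplacian. The $G$'s are sums of
$m\,\p h$, $\p m\,\p h$, $h$, $V$, $\p N$ and $Q$, with coefficients
bounded in $X$. By (\ref{eq-X}) and Lemma \ref{lem-X}(b), their $X$
norms are at most $C\eta^{3/2}$. Also, for $r,t\in I$,
\begin{equation}
\label{eq-time}
\|P_j(\chi h)(r)-P_j(\chi h)(t)\|_\infty\le C\kappa c_j|t-r|.
\end{equation}

Suppose first that $2^{-j}\le t-t'$, so that $j\ge1$. Apply $P_j$ to
the equation and integrate over $[t-2^{-j},t]$. The boundary terms are
at most $C\kappa c_j$, and the right side contributes at most
$C\eta^{3/2}c_j$. By (\ref{eq-time}) we may replace $h(r)$ by $h(t)$ in
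the Laplacian, with an error $C\kappa c_j$. Since $N_0\ge\Lambda^{-1}$,
we obtain $2^{-j}\|\Delta_EP_j(\chi h)(t)\|_\infty\le C\eta^{3/2}c_j$,
and hence
$$2^j\|P_j(\chi h)(t)\|_\infty\le C\eta^{3/2}c_j.$$

If $2^{-j}>t-t'$, then (\ref{eq-time}) with $r=t'$ bounds the same
quantity by $C\eta c_j$. This proves the first statement. When
$t=t'+\tau$ and $2^{-j}>\tau$, we bound it instead by
$C2^j\|h\|_\infty\le C\tau^{-3/2}\kappa^2c_j\le C\eta^{3/2}c_j$.
\end{proof}

Next we turn to the particles. Divide the charts into a bounded number
of classes, so that the balls of radius $4$ in one class are disjoint.
Fix a class. Let $\zeta$ be a cutoff that equals $1$ on the ball of
radius $3$ and is supported in the ball of radius $4$. For
$\xi\in B=\{|\xi|\le3\Lambda\}\subset\mathbb R^n$, put
$S_0(x,\xi)=\zeta(x)\,\xi\cdot x$ in each chart of the class, and
$S_0=0$ elsewhere.

\begin{claim}
\label{cl-caustic}
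If $\tau$ and $\eta$ are small, then for every $\xi\in B$ the solution
of (\ref{eq-HJ}) with $S(t')=S_0$ is smooth on $M\times I$, and
$\|S\|_{X^2}\le C$.
\end{claim}

\begin{proof}
By the method of characteristics, $S$ remains smooth as long as its
$C^2$ norm is bounded. By (\ref{eq-w}), $|\nabla S|\le C$. Hence
$|S-S_0|\le C\tau$ and $a$ is uniformly elliptic.

Suppose that $\|S\|_{X^2}\le L$ up to some time. By (\ref{eq-boot}),
(\ref{eq-X}) and Lemma \ref{lem-X}(b), the norms $\|b\|_{X^1}$,
$\|\Theta\|_X$ and the $X$ norm of the right side of (\ref{eq-ray}) are
at most $C(L)$. At time $t'$ we have $\|\Theta\|_X\le C$. So Lemma
\ref{lem-X}(e) gives
$$\|\Theta\|_X\le C+C(L)\tau.$$
The definition of $\Theta$ is the elliptic equation
\begin{equation}
\label{eq-ell}
a^{ij}\p_i\p_jS=\Theta+a^{ij}(\Gamma^l_{ij}\p_lS+wk_{ij}).
\end{equation}
The last term has $X$ norm at most $C(L)\eta^{3/4}$. Let $a_0$ be the
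matrix $a$ formed from $\bar g$ and $S_0$. It is bounded in $C^1$
independently of $L$. Interpolation gives
$|\p S-\p S_0|\le C(L)\tau^{1/2}$, and then
$$\|a-a_0\|_X\le C\|a-a_0\|_{C^{1/2}}\le C(L)(\tau^{1/2}+\eta^{3/4})^{1/2}.$$
Applying Lemma \ref{lem-X}(d) with the coefficients $a_0$, we get
$$\|S\|_{X^2}\le C_1+C(L)(\tau^{1/2}+\eta^{3/4})^{1/2},$$
where $C_1\ge\|S_0\|_{X^2}$ does not depend on $L$. Take $L=2C_1$, and
then $\tau$ and $\eta$ so small that the right side is less than $L$.
The claim follows by continuity.
\end{proof}

\begin{claim}
\label{cl-energy}
On $I$ we have $E(t)\le CE(t')$.
\end{claim}

\begin{proof}
Let $\cE(t)^2=E(t')^2+\int_{t'}^tE^2$. By Gronwall's inequality it is
enough to prove $E\le C\cE$.

We begin with the metric, using the momentum constraint as in
\cite{RS}. For $|\alpha|\le s$ write $\hat k=\p^\alpha k$,
$\hat h=\p^\alpha h$ and $\hat V_j=\p^\alpha V_j$. From
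(\ref{eq-evol}), (\ref{eq-constr}) and (\ref{eq-k}),
\begin{gather*}
\p_t\p_a\hat h=-2N\p_a\hat k+\dots,\qquad g^{ij}\p_i\hat k_{jl}=\dots,\\
\p_t\hat k_{ij}=-\frac N2g^{ab}\p_a\p_b\hat h_{ij}
+\frac N2(\p_i\hat V_j+\p_j\hat V_i)+\dots.
\end{gather*}
The omitted terms are $\p^\alpha\p^2N$ and products of derivatives of
$h,\p h,k,N,\p N,\cM$ of total order at most $s$. By (\ref{eq-N}) and
Lemma \ref{lem-moser}, their $L^2$ norms are at most $CE$.
Differentiate
$$\sum_{\chi,\alpha}\int\chi^2\Big(|\hat k|_g^2+\frac14|\p\hat h|_g^2\Big)dx$$
in time. The terms with $\p^2\hat h$ and $\p\hat k$ cancel after an
integration by parts. In the term with $\p\hat V$ we move the
derivative to $\hat k$, where it produces $g^{ij}\p_i\hat k_{jl}$. All
coefficients are Lipschitz, so what remains is at most $CE^2$.
Together with $\p_th=-2Nk$, this gives
\begin{equation}
\label{eq-grav}
\|h\|_{H^{s+1}}+\|k\|_{H^s}\le C\cE.
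\end{equation}

Now fix a class and $\xi\in B$. By Claim \ref{cl-caustic}, $\p^2S$,
$\Theta$ and $\p b$ are bounded. Differentiate (\ref{eq-ell}) up to $s$
times. The commutator on the left is a sum of products of derivatives
of $\p a$ and $\p^2S$ of total order at most $s-1$. So the $H^2$
estimate, Lemma \ref{lem-moser} and (\ref{eq-grav}) give
$\|S\|_{H^{s+2}}\le C(\|\Theta\|_{H^s}+\|S\|_{H^{s+1}}+\cE)$.
By interpolation,
$$\|S\|_{H^{s+2}}\le C(\|\Theta\|_{H^s}+\cE).$$
When we differentiate (\ref{eq-ray}) up to $s$ times, the commutator
consists of products of derivatives of $\p b$ and $\Theta$ of total
order at most $s$. Hence
$$\frac d{dt}\|\Theta\|_{H^s}^2\le
C\big(\|\Theta\|_{H^s}^2+\|S\|_{H^{s+2}}^2+E^2\big).$$
Since $\|\Theta(t')\|_{H^s}\le CE(t')$, the last two inequalities imply
\begin{equation}
\label{eq-S}
\sup_{\xi\in B}\|S(t,\cdot,\xi)\|_{H^{s+2}}\le C\cE.
\end{equation}
This is one derivative better than (\ref{eq-HJ}) alone would give.

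We also need derivatives in $\xi$. Differentiating (\ref{eq-HJ}) shows
that $y=\p_\xi S$ satisfies $\p_ty+b\cdot\p_xy=0$. As $\p_xb$ is
bounded, so is $\p_xy$, and therefore so is $\p_\xi b$. A derivative of
$\p_xS$ that contains a $\xi$-derivative is a derivative of $y$ of the
same order. Hence, by (\ref{eq-S}),
\begin{equation}
\label{eq-mixed}
\|\p_xS\|_{H^{s+1}(M\times B)}\le C\big(\cE+\|y\|_{H^{s+1}(M\times B)}\big).
\end{equation}
For the rest of this claim, Sobolev norms of $y$, $b$ and $F$ are taken
on $M\times B$. By Lemma \ref{lem-moser}, $\|b\|_{H^{s+1}}$ is at most
$CE$ plus a multiple of (\ref{eq-mixed}). Differentiate the equation
for $y$ up to $s+1$ times in $(x,\xi)$. The commutator consists of
products of derivatives of $\p_{x,\xi}b$ and $\p_xy$ of total order at
most $s$. There is no transport in $\xi$, so no boundary terms appear.
We get
$$\frac d{dt}\|y\|_{H^{s+1}}^2\le C\big(\|y\|_{H^{s+1}}^2+\cE^2+E^2\big),$$
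and consequently
\begin{equation}
\label{eq-y}
\|\p_xS\|_{H^{s+1}(M\times B)}\le C\cE,\qquad
\|b\|_{H^{s+1}}\le C(\cE+E).
\end{equation}

Let $\tilde f$ solve the linear Vlasov equation of $\mathbf g$ with
data $\sum\chi f(t')$, where the sum is over the charts of our class.
For small $\tau$ it stays supported over the balls of radius $2$. The
bounded function
$$F(t,x,\xi)=\tilde f\big(t,x,\p_xS(t,x,\xi)\big)$$
satisfies $\p_tF+b\cdot\p_xF=0$, and at time $t'$ it coincides with
$\tilde f$ in the charts. The commutator of this equation with up to
$s$ derivatives consists of products of derivatives of $\p_{x,\xi}b$
and $F$ of total order at most $s$. So Lemma \ref{lem-moser} and
(\ref{eq-y}) give $\|F\|_{H^s}\le C\cE$.

On a ball of radius $2$ in our class,
$\p_\xi\p_xS=\p_xy=\mathrm{Id}+O(\tau)$, because $y(t')=x$ on the ball
of radius $3$. Thus $\Psi(x,\xi)=(x,\p_xS)$ is a diffeomorphism onto
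its image, with $\p\Psi$ and $(\p\Psi)^{-1}$ bounded. Every particle in
the support of $\tilde f$ starts on the graph of $dS(\cdot,\xi)$ for
some $\xi\in B$, and it stays there. Hence the images of these maps
cover the support of $\tilde f$. By (\ref{eq-comp}) and (\ref{eq-y}),
$\|\tilde f\|_{H^s}\le C\cE$. Summing over the classes gives
$\|f\|_{H^s}\le C\cE$, and so $E\le C\cE$.
\end{proof}

For small $\eta$ and large $J$, Claims \ref{cl-metric} and
\ref{cl-energy} strictly improve (\ref{eq-boot}). Therefore $I$ is all
of $[t',t'+\tau]\cap[0,\delta/\ell)$. To repeat the step we have to
restore the bound on $V-W$.

\begin{claim}
\label{cl-reset}
Suppose $t''=t'+\tau<\delta/\ell$. After moving the solution by a
diffeomorphism and changing $W$, we have at time $t''$
$$\|h\|_{X^1}\le\eta,\quad\|V-W\|_\infty\le\ell,\quad
D\le D(t')+C_0\ell,\quad E\le C_0E(t'),$$
where $C_0\ge2$ depends only on $n$, $s$ and $\Lambda$.
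\end{claim}

\begin{proof}
At time $t''$ solve
$$g^{ab}\bar\nabla_a\bar\nabla_bY-Y=V-W$$
for a vector field $Y$. The maximum principle for $|Y|_{\bar g}^2$
gives $\|Y\|_\infty\le\|V-W\|_\infty$. As the operator has index zero,
the solution exists. Using in turn interior $W^{2,q}$ estimates with
(\ref{eq-drift}), Lemma \ref{lem-X}(d) with (\ref{eq-X}), and the
argument for (\ref{eq-N}), we obtain
$$\|Y\|_{C^{3/2}}\le C\ell,\qquad\|Y\|_{X^2}\le C\kappa,\qquad
\|Y\|_{H^{s+2}}\le CE.$$
So $\phi(x)=\exp^{\bar g}_xY(x)$ is a diffeomorphism. Push the solution
forward by $\phi$, denote the new quantities by primes, and set
$W'=W-Y$.

The field $-V'\circ\phi$ is the tension field of
$\phi:(M,g)\to(M,\bar g)$, that is,
$$V'^i\circ\phi=-g^{ab}\big(\p_a\p_b\phi^i-\Gamma^c_{ab}\p_c\phi^i
+\bar\Gamma^i_{cd}(\phi)\,\p_a\phi^c\p_b\phi^d\big).$$
In a chart, $\phi=x+Y+O(\ell|Y|^2)$, $\Gamma=O(\eta)$ and
$\bar\Gamma=O(\ell)$. Hence
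$$V'\circ\phi=V-g^{ab}\bar\nabla_a\bar\nabla_bY+O(\eta\ell)=W'+O(\eta\ell).$$
Also $|W'\circ\phi-W'|\le C\|W'\|_{C^1}\|Y\|_\infty\le C\eta\ell$. For
small $\eta$ this gives $\|V'-W'\|_\infty\le\ell$.

Next, $\phi^*h'=h+(\bar g-\phi^*\bar g)$. By Lemma \ref{lem-X}(b), (c)
and Claim \ref{cl-metric},
$$\|h'\|_{X^1}\le C(\|h\|_{X^1}+\|Y\|_{X^2})\le C\eta^{3/2}\le\eta.$$
The same identity gives $\|h'\|_\infty\le\|h\|_\infty+C\|Y\|_{C^1}$.
With (\ref{eq-drift}) this proves the bound on $D$.

Finally, apply (\ref{eq-comp}) to $h'$, $\p h'$ and $k'$ with the map
$\phi$, and to $f'$ with the cotangent lift of $\phi$. The derivative
of this lift involves two derivatives of $Y$, which are bounded and
have $H^s$ norm at most $CE$. Thus $E'\le CE$, and Claim
\ref{cl-energy} finishes the proof.
\end{proof}

We can now fix $\delta$. Choose it so that
$$\frac{C_0\delta}\tau\le\kappa^2,\qquad
\frac{\delta\log_2C_0}{\kappa\tau}\le\frac18.$$
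This choice does not involve the frozen slice. Suppose that $i$ steps
have been completed, so that $i\le\delta/(\ell\tau)=\delta J/(\kappa\tau)$.
By Claim \ref{cl-reset},
$$D\le iC_0\ell\le\kappa^2,\qquad E\le C_0^{\,i}\,2^{J/8}\le2^{J/4}.$$
So the time $i\tau$ is good, and the process goes on. After finitely
many steps it reaches an interval whose right end is $\delta/\ell$. On
that interval $E$ is bounded, and the coordinates differ from the
original ones by one fixed smooth diffeomorphism.

Return to the original solution. We have shown that for every $s$ it
is bounded in $H^{s+1}\times H^s\times H^s$ up to $t_*$. The metrics
are uniformly positive, and $f$ is supported in a fixed compact set.
By the evolution equations, $(g,k,f)$ converges smoothly to data that
satisfy the constraints and have $\tr k=t_*$. The lapse operator in
(\ref{eq-constr}) is invertible for these data, since $t_*\ne0$. Hence
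$N$ converges as well, and the equations show that the solution is
smooth on $[t_0,t_*]$.

Take a development of the limiting data. The lapse operator is the
linearization of the mean curvature. By the implicit function theorem,
a neighborhood of the initial slice is therefore foliated by CMC
slices, parametrized by their mean curvature. In this gauge the
equations determine all time derivatives at $t_*$ from the data, so the
two solutions join smoothly. This extends the solution past $t_*$.
\end{proof}

Theorem \ref{thm-main} identifies the only possible obstruction to
reaching all negative values of the mean curvature.

\begin{corollary}
Let $[t_0,t_+)\subset(-\infty,0)$ be the maximal interval of existence,
among negative times, of a CMC solution of the Einstein--Vlasov system
with data as in Theorem \ref{thm-main}. Either $t_+=0$, or
$|k|+|\nabla N|$ is unbounded as $t\to t_+$.
\end{corollary}

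\begin{proof}
If $t_+<0$ and this quantity is bounded, Theorem \ref{thm-main}
contradicts maximality.
\end{proof}

Reversing time changes the sign of $t$, so the case $t_0>0$ of Theorem
\ref{thm-main} gives the corresponding statement in the contracting
direction. We make no claim about massless particles, for which the
matrix $a$ degenerates.

\section{Perfect fluids under the Einstein flow}

The same argument answers the other half of Shao's question. Let
$$\mathbf T=(\rho+\mathsf p)\,u\otimes u+\mathsf p\,\mathbf g,$$
where $\rho>0$, the vector $u$ is future directed, unit and timelike,
and the pressure $\mathsf p(\rho)\ge0$ is smooth with
$0<\mathsf p'<1$. Let $\vec u$ be the projection of $u$ to the slices,
and put $Z=(\log\rho,\vec u)$. Fluids form shocks even in Minkowski
space, so here we include a condition on the matter.

\begin{theorem}
\label{thm-euler}
Let $M$ be closed of dimension $n\ge3$ and let $0\notin[t_0,t_*]$. A
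smooth CMC solution of the Einstein--Euler system on $M\times[t_0,t_*)$
extends past $t_*$ if
$$\sup_{M\times[t_0,t_*)}\big(|k|+|\nabla N|+|Z|+|\nabla Z|\big)<\infty.$$
\end{theorem}

\begin{proof}
The quantity $\bric(\nu,\nu)$ is nonnegative and bounded, so $N$ is
bounded above and below as in Lemma \ref{lem-apriori}. Enlarge
$\Lambda$ to bound $|Z|+|\nabla Z|$, and let constants depend also on
the equation of state. Rescale the metric as before, leaving $\rho$ and
$|\vec u|$ unchanged. The Euler equations are preserved, and the matter
terms $\cM$ become $\ell^2$ times smooth functions of $(g,Z)$. In the
definition of $E$ replace $\|f\|_{H^s}$ by $\|Z\|_{H^s}$. Then
(\ref{eq-N})--(\ref{eq-X}), Claim \ref{cl-metric} and (\ref{eq-grav})
hold with the same proofs. Claim \ref{cl-caustic} is not needed.

It remains to estimate $Z$ on $I$. The relativistic Euler equations are
symmetric hyperbolic with respect to spacelike slices
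\cite[Chapter IX]{CB2}. In the frame $(\nu,\p_i)$ they take the form
$$A^0\p_tZ+NA^i\p_iZ=G.$$
The matrices $A^0>0$ and $A^i$ are symmetric and depend smoothly on
$(g,Z)$. The term $G$ is linear in $(\p g,k,\p N)$, with coefficients
smooth in $(g,N,Z)$. The frame has no connection coefficient containing
$\p_tN$, so this derivative does not occur.

Since $\nabla Z$ and $\p h$ are bounded, so is $\p Z$. By the equation,
$\p_tZ$ and $\p_tA^0$ are then bounded too. Multiply the system by
$(A^0)^{-1}$, differentiate up to $s$ times, and use Lemma
\ref{lem-moser}. We obtain
$$\frac d{dt}\sum_{\chi,\,|\alpha|\le s}\int\chi^2
\langle A^0\p^\alpha Z,\p^\alpha Z\rangle\,dx\le CE^2.$$
Together with (\ref{eq-grav}), this proves Claim \ref{cl-energy}. In
Claim \ref{cl-reset} the tensor $Z$ is treated like $k$. The iteration
is unchanged, and it gives smooth limiting data at $t_*$ with $\rho>0$.
Such data have a smooth development \cite[Chapter IX]{CB2}, and the
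solution extends as in the proof of Theorem \ref{thm-main}.
\end{proof}

\end{document}
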